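\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{enumerate, amsmath, amsfonts, amssymb, amsthm, xcolor, a4wide, hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\bt}{\boldsymbol{t}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\eqdef}{:=}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\jump}{jump}
\DeclareMathOperator{\conv}{conv}
\definecolor{darkblue}{rgb}{0,0,0.7}
\newcommand{\defn}[1]{\textsl{\color{darkblue} #1}}

\title{Multiassociahedra without fans}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The multiassociahedron $\Delta_{n,k}$ is the simplicial sphere whose facets are the $k$-triangulations of a convex $n$-gon.
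We prove that it is not realized by any complete simplicial fan as soon as $k$ and $n-2k$ exceed two absolute constants.
One cannot even choose vectors for its vertices so that any two adjacent facets lie on opposite sides of their common ridge.
The same holds for the multi-cluster complexes of types $B$ and $D$.
Hence, even the fan version of the polytopality problem of Jonsson and of Knutson and Miller has a negative answer.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Most relatives of the associahedron come to geometric life in two acts.
In the first, one finds a complete fan whose chambers are the combinatorial objects and whose walls are the flips.
In the second, one shows that this fan is the normal fan of a polytope.
This is how generalized associahedra~\cite{ReadingSpeyer, HLT} and quotientopes~\cite{Reading, PS19} were obtained.
It is also the plot of the construction of Hochschild polytopes by V.~Pilaud and D.~Poliakova~\cite[Sect.~2.4]{PP}, whose fan arises by gluing normal cones of the multiplihedron.
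Many more examples are gathered in~\cite{PSZ}, and one would like to know how far this scenario can go.
We show that for the best known remaining candidate, already the first act is impossible.

This candidate is the multiassociahedron $\Delta_{n,k}$, where triangulations are replaced by maximal sets of diagonals of the $n$-gon with no $k+1$ pairwise crossing ones.
J.~Jonsson proved that it is a sphere~\cite{Jonsson} and conjectured that it is polytopal (see~\cite{CRS} for the history).
It is a subword complex~\cite{PilaudPocchiola, Stump}, so that this conjecture is a case of the question of A.~Knutson and E.~Miller~\cite[Question~6.4]{KM} on the polytopality of spherical subword complexes.
Besides the case $k=1$, polytopes were found for $n \le 2k+3$~\cite{PS09} and for a few small parameters~\cite{BP, CRS}.
Other classes of subword complexes were realized in~\cite{PilaudStump}, and recently in~\cite{BGS, Li}.

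Much of the effort has therefore gone into the first act.
N.~Bergeron, C.~Ceballos and J.-P.~Labb\'e~\cite{BCL} realized $\Delta_{2k+4,k}$ as a complete simplicial fan for all $k$, by translating the problem into sign conditions on a Gale dual matrix.
These conditions were studied further in~\cite{Labbe}.
Fans are also known for all $n \le 13$, except for $(n,k) = (12,3)$ and $(13,3)$~\cite{BCL, Manneville, CRS}.
The closest negative result is due to L.~Crespo Ruiz and F.~Santos~\cite{CRS}: for $k \ge 3$ and $n \ge 2k+6$, the particular vectors given by cofactor rigidity on points in convex position do not realize $\Delta_{n,k}$ as a fan.

We prove that no vectors at all do so when $k$ and $n-2k$ are large (Theorem~\ref{thm:main} and Corollary~\ref{coro:main}).
In other words, these vertex decomposable spheres are not star-shaped.
In particular they are not polytopal, and they cannot be obtained by gluing the cones of any fan.

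The proof looks at wiring diagrams in which $2m$ wires travel in $m$ pairs of twins.
The two wires of a twin may cross anywhere along their common journey.
In the Gale dual of a fan, this gives $m$ classes of vectors in dimension $m$, all of whose colorful determinants have the same sign.
We first use Ramsey's theorem and linear programming to degenerate these vectors.
We then show that in the limit, a positive proportion of the pairs of twins collide where they meet, meaning that they have vectors in a common member of a small family of subspaces.
Finally, we show that the sign condition forbids so many collisions.

Several tools are borrowed.
The Gale dual point of view is that of~\cite{BCL}.
The extraction of rapidly growing coordinates from long sequences of vectors is in the spirit of~\cite{BLN, Por}.
Our prices are the dual variables of a valuated matroid assignment problem~\cite{DW, Murota}.
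The last step combines the isotropic position of~\cite{Barthe, Forster} with an inequality of L.~Gurvits~\cite{Gurvits}, and follows the comparison of a permanent with a determinant used by S.~Friedland~\cite{Friedland} to find even cycles in digraphs.

The plan is the following.
Section~\ref{sec:twins} states the result and introduces twin words.
Section~\ref{sec:prices} sets up the degeneration, and Section~\ref{sec:limit} finds many collisions in the limit.
Section~\ref{sec:determinants} bounds the number of collisions and concludes.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Multiassociahedra and twin words}
\label{sec:twins}

In this section, we state our result (Section~\ref{subsec:statement}), pass to the Gale dual (Section~\ref{subsec:coherent}), and describe the reduced words on which the proof relies (Section~\ref{subsec:twinWords}).

\subsection{Multiassociahedra}
\label{subsec:statement}

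\begin{definition}
For $n \ge 2k+1$, a diagonal of a convex $n$-gon is \defn{$k$-relevant} if it has at least $k$ vertices on each side.
The \defn{multiassociahedron} $\Delta_{n,k}$ is the simplicial complex of sets of $k$-relevant diagonals containing no $k+1$ pairwise crossing diagonals.
\end{definition}

\begin{definition}[\cite{KM, CLS}]
Let $W$ be a finite Coxeter group with longest element $w_\circ$.
Let $\bc$ be a word containing each simple reflection once, and $\mathbf{w}_\circ(\bc)$ be the lexicographically first subword of $\bc\bc\bc\cdots$ which is a reduced word for $w_\circ$.
The \defn{multi-cluster complex} $\Delta_k(W)$ is the simplicial complex on the positions of $\bc^k \mathbf{w}_\circ(\bc)$ whose facets are the complements of the reduced words for~$w_\circ$.
\end{definition}

This complex is a sphere which does not depend on $\bc$, and $\Delta_{n,k}$ is isomorphic to $\Delta_k(A_{n-2k-1})$, see~\cite{PilaudPocchiola, Stump, CLS}.

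\begin{definition}
A \defn{local realization} of a pure simplicial complex assigns a vector $\rho_q$ of a real vector space to each vertex $q$, in such a way that
\begin{itemize}
\item the vectors of each facet form a basis,
\item for any two distinct facets $R \cup \{q\}$ and $R \cup \{q'\}$, the vectors $\rho_q$ and $\rho_{q'}$ lie on opposite sides of the hyperplane spanned by the vectors of $R$.
\end{itemize}
\end{definition}

The rays of a complete simplicial fan form a local realization of its underlying complex.

\begin{theorem}
\label{thm:main}
There are integers $r_\circ$ and $k_\circ$ such that $\Delta_k(W)$ has no local realization whenever $k \ge k_\circ$ and $W$ has a standard parabolic subgroup of type $A_{r_\circ}$.
\end{theorem}

\begin{corollary}
\label{coro:main}
Let $k \ge k_\circ$.
No complete simplicial fan realizes the multiassociahedron $\Delta_{n,k}$ for $n > 2k+r_\circ$, nor the multi-cluster complexes $\Delta_k(B_r)$ and $\Delta_k(D_r)$ for $r > r_\circ$.
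\end{corollary}

\subsection{Coherent families}
\label{subsec:coherent}

Throughout, $m \ge 9$ is a power of $3$, and $N \eqdef \binom{2m}{2} = 4\binom{m}{2}+m$.
We identify the simple transposition $(s \;\, s+1)$ of $[2m]$ with its \defn{level} $s \in [2m-1]$.

\begin{definition}
Let $T$ be a totally ordered set of \defn{times}.
A \defn{timed reduced word} is a set of $N$ pairs $(s_i,t_i) \in [2m-1] \times T$ such that $t_1 < \dots < t_N$ and $s_1 \cdots s_N$ is a reduced word for the longest permutation of $[2m]$.
A family of vectors $\gamma_s(t)$, for $s \in [2m-1]$ and $t \in T$, in an $N$-dimensional space over an ordered field is \defn{coherent} if
\begin{itemize}
\item the vectors of each timed reduced word form a basis,
\item when two timed reduced words have $N-1$ pairs in common, the two remaining vectors lie on the same side of the hyperplane spanned by the common ones.
\end{itemize}
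\end{definition}

Coherent families are essentially the signature matrices of~\cite{BCL}, and the next lemma is standard.

\begin{lemma}
\label{lem:Gale}
If $W$ has a standard parabolic subgroup of type $A_{2m-1}$ and $\Delta_k(W)$ has a local realization, then there is a real coherent family with times $[k]$.
\end{lemma}

\begin{proof}
Write $w_\circ = w'w''$, where $w'$ is the longest element of the subgroup.
Let $Q$ be the set of positions of $\bc^k \mathbf{w}_\circ(\bc)$.
By the subword property, some set $P$ of positions in the factor $\mathbf{w}_\circ(\bc)$ forms a reduced word for $w''$.
Identify $(s,t)$ with the position of $s$ in the $t$th copy of $\bc$.
The union of $P$ with any timed reduced word is then the complement of a facet.

Set $\rho_q = 0$ if $q$ is not a vertex.
Let $Z \subseteq \R^Q$ be the sum of $\R^P$ and of the space of all vectors $(\psi(\rho_q))_{q \in Q}$, where $\psi$ is a linear form.
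Let $\gamma_q$ be the image in $\R^Q/Z$ of the $q$th unit vector.
As the values of $\psi$ on a facet are arbitrary and determine $\psi$, each timed reduced word gives a basis of $\R^Q/Z$.
If two of them correspond to facets $R \cup \{q\}$ and $R \cup \{q'\}$, then a nonzero form $\psi$ vanishing on $R$ gives a linear dependence among their vectors, with coefficients of opposite signs on $\gamma_q$ and~$\gamma_{q'}$.
\end{proof}

Theorem~\ref{thm:main} thus follows, with $r_\circ = 2m-1$, from the next statement, whose proof is completed in Section~\ref{subsec:proof}.

\begin{proposition}
\label{prop:main}
If $m$ is large enough, there is an integer $k_\circ$ such that no real family with times $[k_\circ]$ is coherent.
\end{proposition}

\subsection{Twin words}
\label{subsec:twinWords}

We read words as wiring diagrams, and we group the $2m$ wires into $m$ \defn{twins} formed by two consecutive wires.
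Fix a reduced word for the longest permutation of $[m]$, seen as a wiring diagram of the twins.
We call its letters \defn{sites}, so that there is one site for each pair of twins.
At a site with letter $j$, the two twins exchange the levels $2j-1$ and $2j+1$.

\begin{definition}
Choose at each site one of its two twins, called the \defn{leader}.
For a site with letter~$j$, denote by $A$ the leader and by $B$ the other twin, and by $\ell$ and $\ell'$ their levels before the site, so that $\{\ell, \ell'\} = \{2j-1, 2j+1\}$.
The \defn{twin word} is obtained by replacing each site by the following nine letters, read from left to right:
\[
\begin{array}{l|ccccccc}
\text{level } \ell & A^- & & b & & & & B^+ \\
\text{level } 2j & & a & & A^0 & & d & \\
\text{level } \ell' & B^- & & & & c & & A^+
\end{array}
\]
Two letters in the same column are read by increasing level.
The letters $a,b,c,d$ are \defn{crossings}.
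The letters $A^-, A^0, A^+$ are \defn{contacts} of the twin $A$, and $B^-, B^+$ are contacts of the twin $B$.
\end{definition}

We identify the letters of the twin word with their positions $x \in [X]$, where $X \eqdef 9\binom{m}{2}$, and we denote by $s(x)$ the level of $x$.
We distribute them into $N$ \defn{colors}: each crossing is a color by itself, and the contacts of each twin form a color.
A \defn{transversal} consists of one letter of each color.

\begin{lemma}
\label{lem:transversal}
Each transversal is a reduced word for the longest permutation of $[2m]$.
\end{lemma}

\begin{proof}
The letters $abcd$ cross both wires of $A$ with both wires of $B$.
After $ab$, the two wires of $A$ are adjacent at level $2j$.
Hence each contact of a twin exchanges the two wires of this twin, and any two wires cross exactly once in a transversal.
\end{proof}

Identify the twins with the points of an affine space over $\mathbb{F}_3$.
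Its lines partition the sites into $\frac13\binom{m}{2}$ \defn{triples}.
An \defn{orientation} is a choice of leaders such that the three sites of each triple have distinct leaders.
There are two possibilities for each triple, and reversing a triple only exchanges the levels of $b$ and $c$ in its three sites.

In any orientation, each twin has $5(m-1)/2$ contacts.
We define the \defn{weight} $p_x$ to be $1$ if $x$ is a crossing and $\frac{2}{5(m-1)}$ if $x$ is a contact.
These weights do not depend on the orientation, and each color has total weight $1$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Tokens and prices}
\label{sec:prices}

From now on, we assume that there are real coherent families with times $[k]$ for all $k$.
In this section, we expand a coherent family in bases where its coordinates grow at very different speeds (Section~\ref{subsec:tokens}), we balance these coordinates against the weights (Section~\ref{subsec:prices}), and we select a good orientation (Section~\ref{subsec:shielded}).

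\subsection{Tokens and rates}
\label{subsec:tokens}

\begin{lemma}
\label{lem:Ramsey}
There are a real closed field $\K$ and a coherent family in $\K^N$ with times $\Q$ such that
\begin{enumerate}[(i)]
\item any $N$ of its vectors are linearly independent,
\item any integer polynomial in the coordinates of the vectors at times $t_1 < \dots < t_r$ has a sign independent of these times.
\end{enumerate}
\end{lemma}

\begin{proof}
As coherence is an open condition, the finite real families may be assumed to satisfy~(i).
By Ramsey's theorem, they contain arbitrarily long subfamilies satisfying~(ii) for any finite list of polynomials.
We conclude by the compactness theorem, as in the classical construction of order indiscernibles~\cite[Sect.~5.2]{Marker}.
\end{proof}

We fix such a family.
An element of $\K$ is \defn{finite} if its absolute value is bounded by an integer, and it then has a standard part in $\R$.
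Let $\Gamma$ be the quotient of the multiplicative group $\K_{>0}$ by the subgroup of finite elements with finite inverse.
Written additively, it is an ordered $\Q$-vector space.
We denote by $\ord(z) \in \Gamma$ the class of $|z|$ for $z \ne 0$.
Thus, if a sum has a unique term of largest order, it has the sign of this term.
For $\alpha, \alpha' \in \Gamma$, we write $\alpha \ll \alpha'$ if $r|\alpha| < |\alpha'|$ for all integers $r \ge 1$, and $\alpha \asymp \alpha'$ if both are nonzero and neither $\alpha \ll \alpha'$ nor $\alpha' \ll \alpha$.

\begin{lemma}
\label{lem:tokens}
For each level $s$, there is a totally ordered basis $U_s$ of $\K^N$, given by rational functions of vectors at times outside $[0,1]$, such that for $0 < t < 1$,
\[
\gamma_s(t) = \sum_{u \in U_s} \phi_u(t) \, u \qquad\text{with } \phi_u(t) > 0,
\]
and $\ord \phi_{u'}(t) - \ord \phi_u(t)$ is strictly increasing in $t$ for any $u < u'$ in $U_s$.
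\end{lemma}

\begin{proof}
Write $\gamma$ for $\gamma_s$.
The determinants of $N$ vectors $\gamma(t)$ at increasing times have a common sign~$\varepsilon$.
Fix times $l_1 < \dots < l_{N-1} < 0$ and $1 < r_1 < \dots < r_{N-1}$, and for $i \in [N]$ let
\[
\psi_i(v) \eqdef \varepsilon \det \big( \gamma(l_1), \dots, \gamma(l_{i-1}), v, \gamma(r_i), \dots, \gamma(r_{N-1}) \big).
\]
These forms are independent, since $\psi_N \ne 0$ and $\psi_i(\gamma(l_j))$ vanishes for $j < i$ but not for $j = i$.
Let $u_1 < \dots < u_N$ be the dual basis, so that $\phi_{u_i}(t) = \psi_i(\gamma(t)) > 0$.

Fix $i < N$, and for $l_i \le t < t' \le r_i$ let
\[
[t,t'] \eqdef \varepsilon \det \big( \gamma(l_1), \dots, \gamma(l_{i-1}), \gamma(t), \gamma(t'), \gamma(r_{i+1}), \dots, \gamma(r_{N-1}) \big) > 0.
\]
For increasing times, set $\chi(t_1,t_2,t_3,t_4) \eqdef \frac{[t_1,t_4][t_2,t_3]}{[t_1,t_2][t_3,t_4]}$.
The three-term Pl\"ucker relation gives
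\[
\chi(t_1,t_2,t_3,t_4) \, \chi(t_2,t_3,t_4,t_5) = \frac{[t_1,t_4][t_2,t_5]}{[t_1,t_2][t_4,t_5]} > 1.
\]
Hence $\chi > 1$ by Lemma~\ref{lem:Ramsey}\,(ii).
By the same relation, $z(t) \eqdef \phi_{u_{i+1}}(t)/\phi_{u_i}(t) = [l_i,t]/[t,r_i]$ satisfies $z(t')/z(t) = 1 + \chi(l_i,t,t',r_i) > 2$ for $t < t'$.
Inserting intermediate times, we see that $z(t')/z(t)$ exceeds all powers of $2$.
\end{proof}

We call \defn{tokens} the elements of the disjoint union $U$ of the $U_s$, and \defn{token bases} the subsets of~$U$ forming a basis of $\K^N$.
We set $f_u(t) \eqdef \ord \phi_u(t)$ for a token $u$, and $\nu_\beta \eqdef \ord \det \beta$ for a token basis~$\beta$.
All times now lie strictly between $0$ and $1$.
By Lemma~\ref{lem:Ramsey}\,(ii), the validity of a $\Q$-linear inequality between the $\nu_\beta$ and some values $f_u(t)$ only depends on the relative order of the times involved.
We refer to this property as \defn{homogeneity}.

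A \defn{rate} is a $\Q$-linear combination of the functions $f_u$.
By homogeneity, a rate is constant or strictly monotone.
For a rate $g$ and an interval $I = [t,t']$ with $t < t'$, we write $g(I) \eqdef g(t')-g(t)$.
We write $I < J$ if $\max I < \min J$.

\begin{lemma}
\label{lem:scales}
For any nonconstant rates $g$ and $h$, either $g(I) \gg h(J)$ for all intervals $I < J$, or $g(I) \ll h(J)$ for all intervals $I < J$.
\end{lemma}

\begin{proof}
By homogeneity, $|g(I)| \ge |h(J)|$ holds for all $I < J$ or for none.
Cut $I$ into arbitrarily many intervals in the first case, and $J$ in the second.
\end{proof}

\begin{definition}
Fix once and for all intervals $I_1 < \dots < I_X$.
An element $\alpha \in \Gamma$ has \defn{date} $x \in [X]$ if $\alpha \asymp g(I_x)$ for some nonconstant rate $g$.
\end{definition}

By Lemma~\ref{lem:scales}, an element has at most one date, and two elements with distinct dates are comparable for $\ll$.

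\subsection{Prices and depths}
\label{subsec:prices}

Fix an orientation.
Consider for a moment any nonzero ordered $\Q$-vector space $\Gamma'$, with elements $f_{x,u}$ for $x \in [X]$ and $u \in U_{s(x)}$, and $\nu_\beta$ for the token bases $\beta$.

\begin{definition}
A \defn{price vector} is a family $(\pi_u)_{u \in U}$ in $\Gamma'$ with sum zero.
We write $\pi(\beta) \eqdef \sum_{u \in \beta} \pi_u$.
The \defn{pattern} of $\pi$ consists of the sets $O_x$ of tokens of $U_{s(x)}$ maximizing $f_{x,u} - \pi_u$, and of the set~$\mathcal{O}$ of token bases maximizing $\nu_\beta + \pi(\beta)$.
A pattern is \defn{stable} if for each nonzero $\xi \in \Q^U$ with sum zero, the number
\[
\partial(\xi) \eqdef \sum_{x \in [X]} p_x \max_{u \in O_x} (-\xi_u) + \max_{\beta \in \mathcal{O}} \xi(\beta)
\]
is nonnegative, and is positive if the first nonzero coordinate of $\xi$ (for a fixed order on $U$) is negative.
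\end{definition}

Note that a stable pattern remains stable when its sets are enlarged.

\begin{lemma}
\label{lem:equilibrium}
Exactly one price vector has a stable pattern.
We call it the \defn{equilibrium}.
Moreover,
\begin{enumerate}[(i)]
\item it is the only price vector satisfying the linear equations which express the ties in its pattern,
\item there are real numbers $q_{x,u} \ge 0$, vanishing for $u \notin O_x$, and a probability measure on $\mathcal{O}$, such that $\sum_u q_{x,u} = p_x$ for each $x$, and $\sum_x q_{x,u}$ is the probability that $u \in \beta$ for each $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is a first order statement, and the theory of nonzero ordered $\Q$-vector spaces is complete~\cite[Sect.~3.1]{Marker}.
It is thus enough to prove it for $\Gamma' = \Q$.
Then $\partial(\xi)$ is the derivative at $\pi$ in direction $\xi$ of the convex piecewise linear function
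\[
\Phi(\pi) \eqdef \sum_{x \in [X]} p_x \max_{u \in U_{s(x)}} (f_{x,u} - \pi_u) + \max_\beta \big( \nu_\beta + \pi(\beta) \big).
\]
The pattern of $\pi$ is therefore stable if and only if $\pi$ is the lexicographically smallest minimizer of~$\Phi$.
Let $P_s > 0$ be the total weight of the letters of level $s$.
As $\sum_s P_s = N$ and each $U_s$ is a token basis, $\Phi(\pi)$ is at least $\sum_s P_s \big( \pi(U_s)/N - \min_{u \in U_s} \pi_u \big) + \big( \max_s \pi(U_s) - \sum_s P_s \pi(U_s)/N \big)$ up to an additive constant.
All these terms are nonnegative, and they all vanish only at $\pi = 0$.
So the minimizers form a nonempty polytope, which proves the claim.

If $\xi \ne 0$ has sum zero and preserves all ties, then $\partial(-\xi) = -\partial(\xi)$, contradicting stability.
This gives~(i).
Finally, $\partial$ is the support function of the polytope $\conv \{\mathbf{1}_\beta \mid \beta \in \mathcal{O}\} - \sum_x p_x \conv \{\mathbf{1}_{\{u\}} \mid u \in O_x\}$, which lies in the hyperplane of sum zero.
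As $\partial \ge 0$, this polytope contains the origin, which is~(ii).
\end{proof}

A \defn{timing} is a sequence $\bt = (t_1 < \dots < t_X)$ of times.
Let $\pi(\bt)$ be the equilibrium in $\Gamma$ for $f_{x,u} = f_u(t_x)$.
By Lemma~\ref{lem:equilibrium}\,(i), it is given by a formula
\[
\pi_u(\bt) = \text{constant} + \sum_{x \in [X]} \pi_{u,x}(t_x),
\]
where the $\pi_{u,x}$ are rates and the constant is a combination of the $\nu_\beta$.
By homogeneity, the same formula evaluated at another timing has the same pattern, hence gives again the equilibrium.
So \emph{the formula and the pattern do not depend on the timing}.

The bases of $\mathcal{O}$ are called \defn{optimal}.
A token $u \in U_s$ is \defn{optimal at time $\tau$} if it maximizes $f_u(\tau) - \pi_u(\bt)$ on $U_s$.
By homogeneity, this only depends on the place of $\tau$ among $t_1, \dots, t_X$.
We can thus speak of the tokens of any level which are optimal \defn{at a position} $x$, or \defn{in a gap} before, between or after the positions.
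By Lemma~\ref{lem:tokens}, each level has a single optimal token in each gap, and $u \le u'$ whenever $u, u' \in U_s$ are optimal at times $\tau < \tau'$.

\begin{definition}
Let $\bt^-$ and $\bt^+$ be the timings formed by the left and right endpoints of the intervals $I_x$.
The \defn{depth} of a token $u$ is $D(u) \eqdef \pi_u(\bt^+) - \pi_u(\bt^-) = \sum_x \pi_{u,x}(I_x)$.
The \defn{jump} of level $s$ at position $x$ is $\jump_s(x) \eqdef D(u')-D(u)$, where $u$ and $u'$ are the optimal tokens of level $s$ in the gaps just before and just after $x$.
\end{definition}

By Lemma~\ref{lem:scales}, any nonzero difference of depths has a date.

\begin{lemma}
\label{lem:jump}
Let $u < u'$ be tokens of the same level, each of which is optimal at position $x$ or in one of the two adjacent gaps.
Then $D(u')-D(u)$ is positive and has date $x$.
Moreover, $(f_{u'}-f_u)(J) \le 2 \big( D(u')-D(u) \big)$ for any interval $J$ in the interior of $I_x$.
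\end{lemma}

\begin{proof}
Let $g \eqdef f_{u'}-f_u$ and $h_z \eqdef \pi_{u',z} - \pi_{u,z}$.
As $g$ is increasing, we have
\[
g(\tau) \le \pi_{u'}(\bt) - \pi_u(\bt) \le g(\tau')
\]
for any timing $\bt$ and any times $\tau$ and $\tau'$ in the gaps before and after $t_x$.
Moving $t_x$ from one end of $I_x$ to the other gives $h_x(I_x) \ge g(J) > 0$.
For $z \ne x$, keeping $t_x$ in the interior of $J$ and moving $t_z$ from one end of $I_z$ to the other gives $|h_z(I_z)| \le g(J)$.
By Lemma~\ref{lem:scales}, we get $h_z(I_z) \ll h_x(I_x)$ for all $z \ne x$.
We conclude since $D(u')-D(u) = \sum_z h_z(I_z)$.
\end{proof}

\begin{corollary}
\label{coro:jump}
If $u, u' \in U_s$ are optimal at positions $x < x'$, then $D(u')-D(u) = \sum_{z=x}^{x'} \alpha_z$, where each $\alpha_z$ is either zero, or positive with date $z$, and $\alpha_z = \jump_s(z)$ for $x < z < x'$.
\end{corollary}

\subsection{Shielded sites}
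\label{subsec:shielded}

Two twins will be able to avoid a collision by exploiting the order of the commuting crossings $b$ and $c$.
We now show that they cannot always do so for both orders.

\begin{definition}
Consider the ten jumps of the levels $\ell$ and $\ell'$ at the positions $a, b, A^0, c, d$ of a site.
The site is \defn{shielded} if one of $\jump_\ell(a)$ and $\jump_{\ell'}(d)$ is \defn{dominant}, meaning that the nine other jumps are $\ll$ this one.
\end{definition}

\begin{proposition}
\label{prop:shielded}
For some orientation, at least $\frac16\binom{m}{2}$ sites are not shielded.
\end{proposition}

\begin{proof}
Assume that the three sites of a triple are shielded in some orientation.
We claim that one of them is not shielded after reversing this triple.
The statement follows by averaging over all orientations.

Let $\sigma$ be the largest of the three dominant jumps, and write $\equiv$ for equality modulo the convex subspace $\Gamma_0 \eqdef \{\alpha \in \Gamma \mid \alpha \ll \sigma\}$.
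Consider one of the three sites, a level $s \in \{\ell, \ell'\}$, a time $\tau$ between $I_a$ and $I_b$, and a time $\tau'$ between $I_c$ and $I_d$.
The date of $\sigma$ is not one of $b, A^0, c$.
Hence, by Lemma~\ref{lem:scales},
\begin{equation}
\label{eq:slow}
\text{a rate which is constant modulo $\Gamma_0$ on a subinterval of $[\tau,\tau']$ is so on all of $[\tau,\tau']$.}
\end{equation}
Let $u$ and $u'$ be the optimal tokens of level $s$ at times $\tau$ and $\tau'$.
The jumps of level $s$ at $b, A^0, c$ lie in $\Gamma_0$.
Applying the last claim of Lemma~\ref{lem:jump} and~\eqref{eq:slow} to each of them, we see that $f_{u'}-f_u$ is constant modulo $\Gamma_0$ on $[\tau,\tau']$.

Let $\bt \in \{\bt^-, \bt^+\}$.
For $w \in U_s$, the function $g_w \eqdef (f_w - \pi_w(\bt)) - (f_u - \pi_u(\bt))$ is monotone.
It satisfies $g_w(\tau) \le 0$ and $g_w(\tau') \le g_{u'}(\tau') \equiv g_{u'}(\tau) \le 0$, so it is nonpositive modulo $\Gamma_0$ on $[\tau,\tau']$.
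If it vanishes modulo $\Gamma_0$ at an interior time, then it does so on a subinterval, hence on $[\tau,\tau']$ by~\eqref{eq:slow}.
Therefore, the same tokens $w \in U_s$ maximize $f_w(t_b) - \pi_w(\bt)$ and $f_w(t_c) - \pi_w(\bt)$ in $\Gamma/\Gamma_0$.

Let $\pi'(\bt)$ be the equilibrium after reversing the triple.
Reduction modulo $\Gamma_0$ can only enlarge a pattern, so the reductions of $\pi(\bt)$ and $\pi'(\bt)$ are the equilibria in $\Gamma/\Gamma_0$ of the two twin words.
By the previous paragraph, the reversal only exchanges the sets $O_b$ and $O_c$ of the three sites in the pattern of the reduction of $\pi(\bt)$.
As $p_b = p_c$, this pattern remains stable, and uniqueness gives $\pi'(\bt) \equiv \pi(\bt)$.

The depth of the optimal token of a level $s$ at a time $\theta$ outside all $I_x$ equals
\[
\max_{w \in U_s} \big( f_w(\theta) - \pi_w(\bt^-) \big) - \max_{w \in U_s} \big( f_w(\theta) - \pi_w(\bt^+) \big).
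\]
So the reversal preserves all jumps modulo $\Gamma_0$.
In the site of $\sigma$, the dominant jump thus keeps its position and its level.
As $\ell$ and $\ell'$ have been exchanged, this site is no longer shielded.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Clusters and collisions}
\label{sec:limit}

We fix an orientation as in Proposition~\ref{prop:shielded}, and numbers $q_{x,u}$ as in Lemma~\ref{lem:equilibrium}\,(ii).
In this section, we construct a real limit configuration (Section~\ref{subsec:limit}), we cover it by few subspaces (Section~\ref{subsec:clusters}), and we show that two twins share one of these subspaces at many sites (Section~\ref{subsec:collisions}).
All implicit constants are absolute.

\subsection{The limit configuration}
\label{subsec:limit}

Fix a timing $\bt$, and multiply each token $u$ by a positive scalar of order $\pi_u(\bt)$.
The optimal bases are those whose determinant now has the largest order.
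By Cramer's rule, the rescaled token $u$ has finite coordinates in a fixed rescaled optimal basis $\beta_0$.
Let $\bar u \in \R^N$ be their standard part.
A set of tokens gives a basis of $\R^N$ if and only if it is an optimal basis, and the signs of the determinants of these bases are preserved, up to a global sign.

We say that a letter $x$ \defn{uses} a token $u$, or that $(x,u)$ is a \defn{use}, if $q_{x,u} > 0$.
This use has the color of $x$ and the vector $\bar u$.
A set of uses is \defn{colorful} if it has exactly one element of each color.
We list its vectors in a fixed order of the colors.

\begin{lemma}
\label{lem:limit}
\begin{enumerate}[(i)]
\item The space $\R^N$ is the direct sum of the spaces $V_\lambda$ spanned by the vectors $\bar u$ with $D(u) = \lambda$, and $\dim V_\lambda$ is the sum of all $q_{x,u}$ with $D(u) = \lambda$.
\item For a suitable orientation of $\R^N$, all colorful sets have nonnegative determinant.
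\item The vector $q$ is a convex combination of characteristic vectors of colorful bases.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The optimal bases are the same for $\bt^-$ and $\bt^+$, so they all have the same total depth.
If $\bar u$ has a nonzero coordinate on $u_0 \in \beta_0$, then replacing $u_0$ by $u$ in $\beta_0$ gives an optimal basis, so that $D(u) = D(u_0)$.
This proves the decomposition.
Each optimal basis then has $\dim V_\lambda$ tokens of depth $\lambda$, and the formula follows from Lemma~\ref{lem:equilibrium}\,(ii).

(ii) By Lemma~\ref{lem:transversal} and coherence, the determinants $\det(\gamma_{s(x)}(t_x))_{x \in Y}$ of all transversals $Y$ have the same sign.
Expand such a determinant as a sum over all choices of tokens $u_x \in U_{s(x)}$ forming a token basis $\beta$.
The corresponding term has order
\[
\sum_{x \in Y} f_{u_x}(t_x) + \nu_\beta = \sum_{x \in Y} \big( f_{u_x}(t_x) - \pi_{u_x}(\bt) \big) + \big( \nu_\beta + \pi(\bt)(\beta) \big).
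\]
If the pairs $(x,u_x)$ form a colorful basis, then each summand on the right is maximal, for all timings.
If another choice $(u'_x)$ had the same order, this would hold for all timings, so all rates $f_{u_x} - f_{u'_x}$ would be constant, forcing $u_x = u'_x$.
The whole determinant thus has the sign of $\det(u_x)_{x \in Y}$.

(iii) By Lemma~\ref{lem:equilibrium}\,(ii), $q$ lies in the base polytope of the linear matroid on the uses: draw a random optimal basis, and give each of its tokens $u$ to a letter $x$ with probability proportional to $q_{x,u}$.
It also lies in the base polytope of the partition matroid of the colors.
By Edmonds' theorem~\cite{Edmonds}, the intersection of two base polytopes is the convex hull of the common bases.
\end{proof}

For a crossing $x$, let $\bar x$ be the sum of the vectors $\bar u$ of the tokens used by $x$.
By multilinearity and Lemma~\ref{lem:limit}\,(ii),
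\begin{equation}
\label{eq:replace}
\text{a colorful basis remains a basis if the vectors of some crossings $x$ are replaced by $\bar x$.}
\end{equation}
In particular, the vectors $\bar x$ are independent.
Let $E$ be the quotient of $\R^N$ by their span, and $[u] \in E$ be the image of $\bar u$.
We immediately obtain the following statement.

\begin{corollary}
\label{coro:E}
The space $E$ has dimension $m$.
Consider the vectors $[u]$ indexed by the uses $(x,u)$ of the contacts, and colored by the $m$ twins.
Their colorful determinants are all nonnegative for a suitable orientation of $E$, and the vector of their weights $q_{x,u}$ is a convex combination of characteristic vectors of colorful bases of $E$.
\end{corollary}

\subsection{Clusters and labels}
\label{subsec:clusters}

A use $(x,u)$ is \defn{live} if $x$ is a contact, or a crossing which uses at least two tokens.
Its token is then also called live.
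Let $\Lambda \subset \Gamma$ be the set of depths of the live tokens.

\begin{definition}
The \defn{clusters} are the following subsets of $\Lambda$.
The set $\Lambda$ is a cluster.
If $C$ is a cluster with at least two elements, its \defn{children} are the classes of the equivalence relation $\lambda - \lambda' \ll \max C - \min C$ on $C$, and they are again clusters.
The \defn{date} of $C$ is that of $\max C - \min C$.
\end{definition}

The clusters are intervals of $\Lambda$ and form a rooted tree whose leaves are the singletons.
The smallest cluster containing two distinct depths has the date of their difference.

A crossing is \defn{inside} a cluster $C$ if all the tokens it uses have their depth in $C$.
Let $V_C \eqdef \bigoplus_{\lambda \in C} V_\lambda$, let $E_C$ be its image in $E$, and let
\[
\delta(C) \eqdef \dim V_C - \#\{\text{crossings inside } C\},
\qquad\text{so that}\qquad
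\dim E_C \le \delta(C).
\]

\begin{definition}
A cluster $C$ with at least two elements is \defn{regular} if it has exactly two children $C^- < C^+$, at least one of which has $\delta = 1$, and its date is a crossing using exactly two tokens, with one depth in each child.
Otherwise, it is \defn{singular}.
\end{definition}

\begin{lemma}
\label{lem:clusters}
\begin{enumerate}[(i)]
\item We have $1 \le \delta(C) \le \delta(C') \le \delta(\Lambda) = m$ for any clusters $C \subseteq C'$.
\item The sum of $\delta(C)-1$ over pairwise disjoint clusters $C$ is at most $m-1$.
\item The singular clusters have at most $7m$ children in total.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:limit}\,(i), $\delta(C)$ is the total weight of the uses with depth in $C$ whose letter is not a crossing inside $C$.
Hence $\delta(\Lambda) = m$.
By Lemma~\ref{lem:jump}, two tokens used by the same letter $x$ have distinct depths, whose difference has date $x$.
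So the integer $\delta(\{\lambda\})$ is positive for $\lambda \in \Lambda$.
Moreover, if $C$ has children $C_1, \dots, C_r$, then a crossing which is inside $C$ but inside no $C_i$ must be the date of $C$.
The number $\kappa(C)$ of such crossings is thus $0$ or $1$, and
\[
\delta(C)-1 = \sum_{i \in [r]} \big( \delta(C_i)-1 \big) + e(C)
\qquad\text{where } e(C) \eqdef r-1-\kappa(C) \ge 0.
\]
This gives (i) and (ii), and shows that $\sum_C e(C) \le m-1$.

The clusters with $e(C) \ge 1$ have at most $3m$ children in total, since $r \le 3e(C)$.
Any other singular cluster $C$ has two children and $\kappa(C) = 1$, and falls into one of two cases.
In the first, both children have $\delta \ge 2$.
Then $C$ is a branching node of the tree of clusters with $\delta \ge 2$, which has fewer than $m$ leaves by~(ii).
In the second, the date of $C$ uses two tokens with depths in the same child.
The smallest cluster $C'$ containing these two depths has the same date as $C$, so it determines $C$, and it has $\kappa(C') = 0$, hence $e(C') \ge 1$.
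Each case thus occurs at most $m$ times.
\end{proof}

A cluster is \defn{heavy} if $\delta(C) > \sqrt m$, and \defn{light} otherwise.
By Lemma~\ref{lem:clusters}\,(ii), a family of pairwise disjoint heavy clusters has at most $\sqrt m+1$ members.
A regular heavy cluster has one child with $\delta = 1$, and its other child is heavy by the formula above.

\begin{definition}
\label{def:label}
The \defn{label} of a live token $u$ is the subspace $G(u)$ of $E$ defined as follows.
If the cluster $\{D(u)\}$ is heavy, then $G(u)$ is the span of $[u]$.
Otherwise, let $L$ be the largest light cluster containing $D(u)$, and $C$ be its parent.
\begin{itemize}
\item If $C$ is singular, then $G(u) \eqdef E_L$.
\item If $C$ is regular, then $G(u) \eqdef G(u_2)$, where $u_2$ is the token used by the date of $C$ whose depth lies in the heavy child of $C$.
\end{itemize}
\end{definition}

This recursion terminates, since the smallest heavy cluster containing the depth gets smaller.

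\begin{lemma}
\label{lem:labels}
We have $[u] \in G(u)$ for each live token $u$, and the sum of $(\dim G)^2$ over all distinct labels $G$ is $O(m^{3/2})$.
\end{lemma}

\begin{proof}
For the first claim, only the last case of Definition~\ref{def:label} needs an argument.
Let $x$ be the date of $C$, and $u_1$ be the token used by $x$ with depth in $L$.
By Lemma~\ref{lem:limit}\,(iii), some colorful basis contains $(x,u_1)$.
By~\eqref{eq:replace}, $\bar u_1$ is independent of the vectors $\bar z$ of the crossings $z$ inside $L$.
As $\delta(L) = 1$, all these vectors form a basis of $V_L$.
Hence $E_L$ is spanned by $[u_1] = -[u_2]$, and we conclude by induction.

Distinct live tokens of the same level have distinct depths, by Lemma~\ref{lem:jump} and Corollary~\ref{coro:jump}.
The heavy singletons thus give at most $(2m-1)(\sqrt m+1)$ labels, of dimension at most $1$.
The other labels come from at most $7m$ pairwise disjoint light clusters $L$.
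They satisfy $\sum \delta(L) \le 8m$, hence $\sum \delta(L)^2 \le 8m^{3/2}$.
\end{proof}

\subsection{Collisions}
\label{subsec:collisions}

\begin{definition}
A site is \defn{exceptional} if one of its nine positions is the date of a singular cluster, or if a heavy cluster lies strictly between the depths of two of its live uses of the same level.
Otherwise, it is \defn{ordinary}.
\end{definition}

\begin{lemma}
\label{lem:exceptional}
There are $O(m^{3/2})$ exceptional sites.
\end{lemma}

\begin{proof}
There are $O(m)$ sites of the first kind by Lemma~\ref{lem:clusters}\,(iii).
The depths of the uses of a given level weakly increase along the word, so distinct sites of the second kind for this level give disjoint heavy clusters.
Each of the $2m-1$ levels thus accounts for at most $\sqrt m+1$ sites.
\end{proof}

Consider an ordinary site.
Any cluster whose date $z$ lies in this site is regular, so $z$ is a crossing and determines this cluster, which we denote by $C_z$.
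It follows that each contact of the site uses exactly one token, and that each crossing uses one or two.
If a crossing uses two tokens, they have the same label by Definition~\ref{def:label}.
We can thus speak of the depth $D(y)$ and the label $G(y)$ of a contact $y$, and of the label $G(z)$ of a crossing $z$ using two tokens.

\begin{definition}
A \defn{collision} is an ordinary site in which one of the contacts $A^-, A^0, A^+$ has the same label as one of the contacts $B^-, B^+$.
\end{definition}

\begin{proposition}
\label{prop:collision}
An ordinary site is a collision or is shielded.
\end{proposition}

\begin{proof}
For each of the three levels, list the live uses of the site at this level, ordered by position and then by token.
Depths weakly increase along this list.
Call \defn{step} a pair of consecutive entries with distinct tokens $u < u'$.
By Lemma~\ref{lem:jump} and Corollary~\ref{coro:jump}, $D(u')-D(u)$ has a date $z$ weakly between the positions of the two entries.
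Then $D(u) \in C_z^-$ and $D(u') \in C_z^+$, and we say that the step is \defn{at}~$z$.
The crossing $z$ and the steps at $z$ are called \defn{inward} if $C_z^+$ is heavy, and \defn{outward} if $C_z^-$ is heavy.
If they are neither, then $C_z$ is light.
Definition~\ref{def:label} gives
\[
G(u) = G(u') \text{ if $C_z$ is light,} \qquad
G(u) = G(z) \text{ if $z$ is inward,} \qquad
G(u') = G(z) \text{ if $z$ is outward.}
\]
A level has at most one step at $z$, and on the level of $z$ this step joins the two uses of $z$.
So the label of a level can only change in an inward or outward step at a crossing of \emph{another} level, and this other level then has a step of the same direction.

We claim that no level has both an inward and an outward step.
Otherwise, let $H$ and $H'$ be the two corresponding heavy children.
Each contains the depth of an entry of the list.
If they were disjoint, the smallest cluster containing these two depths would have two heavy children and its date in the site, which is excluded.
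So they are nested.
If the outward step came first, the depth of its second entry would separate $H$ from $H'$.
So the inward step comes first.
But then the heavy cluster $H \cap H'$ lies strictly between the first depth of the inward step and the second depth of the outward step, which is excluded as well.
We can thus speak of inward and outward levels.

Assume now that the site is not a collision.
Then the label changes along level $\ell$ (from $A^-$ to $B^+$) and along level $\ell'$ (from $B^-$ to $A^+$), so each of them is inward or outward.
If $\ell$ were inward and $\ell'$ outward, both would change label at crossings of level $2j$, which would be both inward and outward.
Hence $\ell'$ is inward or $\ell$ is outward.
Reversing the orders of the positions and of the depths exchanges $a$ with $d$, $b$ with $c$, $\ell$ with $\ell'$, and inward with outward, and it preserves the definition of shielded sites.
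We can therefore assume that $\ell'$ is inward.

Let $z \in \{a,b,d\}$ be the crossing at which level $\ell'$ first changes label.
Then $G(z) = G(B^-)$, and the level of $z$ is inward.
We distinguish three cases.
\begin{enumerate}[(i)]
\item Assume that $z = a$.
Level $2j$ changes label between $a$ and $A^0$, necessarily at $b$.
So $b$ is inward and $G(b) = G(a) = G(B^-)$.
Level $\ell$ is then inward and changes label between $A^-$ and $b$, necessarily at $a$.
This gives $G(A^-) = G(a) = G(B^-)$, a contradiction.
\item Assume that $z = d$.
Level $2j$ changes label between $A^0$ and $d$, necessarily at $c$, so that $G(A^0) = G(c)$.
But level $\ell'$ has not yet changed label at the uses of $c$.
This gives $G(A^0) = G(c) = G(B^-)$, a contradiction.
\item Assume that $z = b$.
Level $\ell$ is inward and changes label between $A^-$ and $b$, necessarily at $a$.
So $D(A^-) \in C_a^-$, and the first use of $b$ has its depth in the heavy cluster $C_a^+$.
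A step leaving a heavy cluster is outward, so level $\ell$ stays in $C_a^+$.
Thus $C_b \subseteq C_a^+$ and $D(B^+) \in C_a^+$.
The step of level $\ell'$ at $b$ starts from $B^-$, since $b$ precedes $c$.
Thus $D(B^-) \in C_b \subseteq C_a^+$, and $D(A^+) \in C_a^+$ since $\ell'$ is inward.
\end{enumerate}
We are therefore in case~(iii), where $\sigma \eqdef D(B^+)-D(A^-)$ has date $a$, while $D(A^+)-D(B^-) \ll \sigma$.
Applying Corollary~\ref{coro:jump} to these two differences, we see that $\jump_\ell(a) \asymp \sigma$ and that the nine other jumps are $\ll \sigma$.
The site is shielded.
\end{proof}

Combining Propositions~\ref{prop:shielded} and~\ref{prop:collision} with Lemma~\ref{lem:exceptional}, we obtain the following bound.

\begin{corollary}
\label{coro:collisions}
There are at least $\frac16\binom{m}{2} - O(m^{3/2})$ collisions.
\end{corollary}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

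\section{Colorful determinants}
\label{sec:determinants}

In this section, we show that nonnegative colorful determinants prevent small subspaces from being shared by many colors (Section~\ref{subsec:sharing}), and we conclude the proof (Section~\ref{subsec:proof}).

\subsection{Sharing subspaces}
\label{subsec:sharing}

We need the following case of the van der Waerden inequality for stable polynomials.

\begin{theorem}[\cite{Gurvits}]
\label{thm:Gurvits}
Let $M_1, \dots, M_m$ be positive semidefinite $m \times m$ matrices with positive definite sum, and $P(z) \eqdef \det(z_1M_1 + \dots + z_mM_m)$.
Then the coefficient of $z_1 \cdots z_m$ in $P$ is at least
\[
\frac{m!}{m^m} \, \inf_{z_1, \dots, z_m > 0} \frac{P(z)}{z_1 \cdots z_m}.
\]
\end{theorem}

\begin{proposition}
\label{prop:sharing}
Consider finitely many vectors $v_i \in \R^m$, distributed into $m$ colors, with weights $q_i > 0$.
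Assume that all colorful determinants are nonnegative, and that $q$ is a convex combination of characteristic vectors of colorful bases.
Then for any $0 < \eta < 1$, there is a set $S$ of indices of total weight $q(S) \le 7m/\log(1/\eta)$ such that, for any subspace $G$, the vectors $v_i \in G$ with $i \notin S$ have at most $(\dim G)/\eta$ distinct colors.
\end{proposition}

\begin{proof}
We first move the vectors to isotropic position, as in~\cite{Barthe, Forster}.
Let $\Sigma(y) \eqdef \sum_i e^{y_i} v_iv_i^\top$.
By the Cauchy--Binet formula and the assumption on $q$, the smooth function $\log\det \Sigma(y) - \sum_i q_iy_i$ is bounded below.
Its gradient thus tends to zero along some sequence.
Its $i$th partial derivative is $\|w_i\|^2 - q_i$, where the vectors $w_i \eqdef e^{y_i/2} \Sigma(y)^{-1/2} v_i$ satisfy $\sum_i w_iw_i^\top = \mathrm{Id}$.
Pass to a convergent subsequence, and replace $v_i$ by the limit of $w_i/\sqrt{q_i}$.
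The colorful determinants remain nonnegative, and the rank of a subfamily cannot increase.
We can therefore assume that
\[
\|v_i\| = 1 \qquad\text{and}\qquad \sum_A Q_A = \mathrm{Id}, \qquad\text{where } Q_A \eqdef \sum_{i \in A} q_i v_iv_i^\top \text{ for each color } A.
\]

Let $S$ be the set of indices $i$ such that $v_i^\top Q_A v_i < \eta$, where $A$ is the color of $i$.
If $\Pi$ is the orthogonal projection on a subspace $G$, then $\sum_A \operatorname{tr}(\Pi Q_A) = \dim G$.
Each color with a vector $v_i \in G$ such that $i \notin S$ contributes at least $\eta$ to this sum of nonnegative terms.
It only remains to bound $q(S)$.

Set $\omega_i \eqdef \eta^{-1/4}$ for $i \in S$ and $\omega_i \eqdef 1$ otherwise, and let $e_A \eqdef \sum_{i \in A} \omega_i q_i v_i$.
Each color has total weight $1$, so the Cauchy--Schwarz inequality gives
\[
\Big\| \sum_{i \in A \cap S} q_iv_i \Big\|^2 \le \sum_{i \in A \cap S} q_i \sum_{j \in A} q_j \, |v_i^\top v_j| \le \sum_{i \in A \cap S} q_i \big( v_i^\top Q_A v_i \big)^{1/2} \le \eta^{1/2}.
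\]
Hence $\|e_A\| \le 2$.
The determinant $\det(v_Y)$ of a colorful set $Y$ lies between $0$ and $1$.
Hadamard's inequality and multilinearity thus give
\[
2^m \ge \det(e_A)_A = \sum_{Y \text{ colorful}} \det(v_Y) \prod_{i \in Y} \omega_iq_i \ge \sum_{Y \text{ colorful}} \det(v_Y)^2 \prod_{i \in Y} \omega_iq_i.
\]
The last sum is the coefficient of $\prod_A z_A$ in $P(z) \eqdef \det \big( \sum_A z_A \sum_{i \in A} \omega_iq_i v_iv_i^\top \big)$.
By isotropy and the Cauchy--Binet formula, the numbers $\det(v_Y)^2 \prod_{i \in Y} q_i$ define a probability measure on all $m$-sets $Y$ of indices, for which $i \in Y$ has probability $q_i\|v_i\|^2 = q_i$.
The value $P(z)$ is the expectation of $\prod_A \prod_{i \in A \cap Y} z_A\omega_i$, so Jensen's inequality gives
\[
P(z) \ge \prod_A \prod_{i \in A} (z_A\omega_i)^{q_i} = \eta^{-q(S)/4} \prod_A z_A.
\]
As $m!/m^m \ge e^{-m}$, Theorem~\ref{thm:Gurvits} yields $2^m \ge e^{-m} \eta^{-q(S)/4}$.
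We conclude since $4(1+\log 2) < 7$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main} and Theorem~\ref{thm:main}}
\label{subsec:proof}

Assume that there are real coherent families with times $[k]$ for all $k$, so that Sections~\ref{sec:prices} and~\ref{sec:limit} apply.
Let $S$ be the set given by Proposition~\ref{prop:sharing} for the vectors of Corollary~\ref{coro:E} and for $\eta = m^{-1/8}$.

Each collision provides two uses by contacts of its two twins.
Both have weight $\frac{2}{5(m-1)}$, and their vectors lie in a common label $G$ by Lemma~\ref{lem:labels}.
We distinguish two cases:
\begin{itemize}
\item One of these uses lies in $S$.
This happens for at most $\frac{5(m-1)}{2} \, q(S) = O(m^2/\log m)$ collisions.
\item None of them lies in $S$.
Both twins then belong to a set of at most $(\dim G)/\eta$ twins which only depends on $G$.
As a site is determined by its two twins, this happens for at most $\sum_G (\dim G)^2/\eta^2 = O(m^{7/4})$ collisions, by Lemma~\ref{lem:labels}.
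\end{itemize}
Comparing with Corollary~\ref{coro:collisions}, we obtain
\[
\frac16\binom{m}{2} \le O(m^{3/2}) + O(m^2/\log m) + O(m^{7/4}),
\]
which fails when $m$ is large enough.
This proves Proposition~\ref{prop:main}.
Since a coherent family with times $[k]$ restricts to $[k_\circ]$ for $k \ge k_\circ$, Theorem~\ref{thm:main} follows from Lemma~\ref{lem:Gale}.
\qed

\begin{remark}
Both hypotheses of Theorem~\ref{thm:main} are needed, since fans exist for $k = 1$ in all ranks, and for all $k$ in type $A_3$~\cite{BCL}.
Our proof gives a huge value for $r_\circ$, and no explicit value for $k_\circ$ as it relies on compactness.
It would be interesting to find the smallest rank in which fans cease to exist, and to decide whether $\Delta_{n,3}$ has a fan realization for all $n$.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
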